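\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\RE}{Re}
\newcommand{\so}{{\mathcal S_0}}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}

\begin{document}

\title[Weak solutions of the Einstein vacuum equations]{Weak solutions of the
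Einstein vacuum equations---non-uniqueness and transitions from big crunch to big bang}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an approximation theorem for the Einstein vacuum equations in the class of
continuous metrics with square integrable Christoffel symbols. Every smooth, spatially
closed slab with vanishing scalar curvature and positive definite Ricci tensor, e.g., a
slab of a radiation filled Friedmann universe, is a uniform limit of weak vacuum
solutions which are H\"older continuous with every exponent less than one.

As a consequence, a globally hyperbolic weak vacuum solution is not determined by its
past, and limits of such solutions need not obey a Vlasov equation. Moreover, isotropic
singularities occur in vacuum: every metric on a closed three-manifold is the limit metric
of a weak vacuum solution in which a big crunch is followed by a big bang.
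\end{abstract}
\maketitle

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

In \cite{cg:arw} Gerhardt studied spacetimes with an asymptotically Robertson-Walker
(ARW) singularity, where the metric, divided by a scale factor, converges to a product
metric. Joining such a spacetime to its mirror image, he obtained a universe in which a
big crunch is followed by a big bang, and he proved that the rescaled inverse mean
curvature flow crosses the singularity in class $C^3$. He also derived his conditions on
the scale factor from the Einstein equations with an asymptotically perfect fluid. For
the existence of fluid solutions with isotropic singularities see \cite{at}.

Any attempt to follow a spacetime beyond a singularity has to admit metrics which are
not smooth. One then wants to know whether the field equations still determine the future,
and which singularities they allow. The standard class in which the equations make sense
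consists of the continuous metrics with square integrable Christoffel symbols, cf.\
\cite{gt,lm}. It is the class used in Christodoulou's formulation of strong cosmic
censorship \cite{chr}.

We shall show that in this class the vacuum equations do not determine the future, even in
globally hyperbolic spacetimes with almost Lipschitz metrics, and that they allow isotropic
singularities. Both facts follow from a general approximation theorem.

Let $\so$ be a closed three-dimensional manifold and
\begin{equation}
N=(0,T]\times\so ,
\end{equation}
with first coordinate $t$. By a \textit{metric} on $N$ we mean a Lorentzian metric for
which the slices $\{t=\mathrm{const}\}$ are spacelike. They are then Cauchy hypersurfaces.
Nothing is assumed about the limit $t\to0$.

\begin{definition}
If a metric $g$ is continuous and of class $H^1_{\mathrm{loc}}$, then its Christoffel
symbols are locally square integrable, and
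\begin{equation}\label{E:ric}
R_{\alpha\beta}=\pa_\gamma\varGamma^\gamma_{\alpha\beta}
-\pa_\alpha\varGamma^\gamma_{\beta\gamma}
+\varGamma^\gamma_{\gamma\delta}\varGamma^\delta_{\alpha\beta}
-\varGamma^\gamma_{\alpha\delta}\varGamma^\delta_{\beta\gamma}
\end{equation}
defines $\Ric(g)$ as a distribution in the interior of $N$. We call $g$ a \textit{weak
vacuum solution}, if $\Ric(g)=0$.
\end{definition}

\begin{definition}
A smooth metric $g$ with scalar curvature $R$ is called a \textit{subsolution}, if
\begin{equation}
\T(g)=\Ric(g)-\tfrac14Rg
\end{equation}
is positive definite as a quadratic form at every point.
\end{definition}

\begin{rem}
(i) A solution of the Einstein equations with a perfect fluid of velocity $u$ satisfies
$\T=(\rho+p)(u\otimes u+\frac14g)$ and $R=\rho-3p$. Hence it is a subsolution, if
$\rho+p>0$, and $R=0$ in the case of radiation.

(ii) Every four-dimensional ARW space is a subsolution near its singularity, cf.\
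Lemma~\ref{L:arw}.
\end{rem}

Let $\omega$ be a concave modulus of continuity such that
\begin{equation}
\lim_{s\to0}\omega(s)/s=\infty,
\end{equation}
e.g., $\omega(s)=s\log\frac1s$ for small $s$. We write $\norm h_{\omega,t}$ for the sum
of the supremum norm and the $\omega$-H\"older seminorm of a tensor $h$ on
$[\frac t2,t]\times\so$, computed in a fixed finite atlas of $\so$. Our main results are

\begin{thm}\label{T:main}
Let $g$ be a subsolution on $N$ with scalar curvature $R$, and let $\epsilon$ be a
positive continuous function on $(0,T]$.

\textup{(i)} There is a continuous metric $g_*$ of class $H^1_{\mathrm{loc}}$ such that
\begin{equation}\label{E:weak}
\Ric(g_*)=\tfrac14Rg_*
\end{equation}
in the sense of distributions and
\begin{equation}\label{E:close}
\norm{g_*-g}_{\omega,t}\le\epsilon(t)\qquad\forall\,0<t\le T.
\end{equation}
In particular, $g_*$ is a weak vacuum solution, if $R=0$.

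\textup{(ii)} On every compact set the $H^1$-norm of $g_*$ is bounded independently of
$\epsilon$.

\textup{(iii)} If finitely many subsolutions coincide in $\{t\le t_0\}$, then the
corresponding metrics $g_*$ can be chosen to coincide in $\{t\le t_0\}$.
\end{thm}

\begin{thm}\label{T:non}
There are two weak vacuum solutions on $(0,3]\times T^3$, locally H\"older continuous with
every exponent less than one, which coincide in $\{t\le1\}$ and are geometrically distinct
afterwards: the set of points in the future of $\{t=1\}$ whose Lorentzian distance from
this slice is less than $1$ has different volume in the two spacetimes.
\end{thm}

A constant $R$ in Theorem~\ref{T:main} gives the vacuum equations with a cosmological
constant. A non-constant $R$ shows that Schur's lemma fails for weak solutions. The
application to isotropic singularities is Theorem~\ref{T:trans}.

\medskip
Let us compare these results with earlier work. Smooth globally hyperbolic vacuum
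solutions are determined by their data \cite{cbg}, and the Cauchy problem is controlled by
the $L^2$-norm of the curvature \cite{krs}. Luk and Rodnianski proved existence and
uniqueness with merely square integrable Christoffel symbols, assuming additional regularity
along the spheres of a double null foliation, cf.\ \cite{lr}. Theorem~\ref{T:non} shows
that some additional assumption is necessary. We know of no earlier example of
non-uniqueness for globally hyperbolic weak vacuum solutions.

It is classical that high frequency gravitational waves act on the background like null
dust \cite{is,cb}. Burnett \cite{bu} considered uniform limits of smooth vacuum solutions with
bounded first derivatives. The Ricci tensor of the limit is trace-free, see also
\cite{gw}, and he conjectured that the limits are exactly the solutions of the massless
Einstein-Vlasov system. Both directions have been proved under various assumptions on
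gauge, symmetry or size, cf.\ \cite{hl1,hl2,lr,to}. In all these results the waves obey a
transport equation. For weak solutions with $H^1$-bounds this constraint disappears, cf.\
Proposition~\ref{P:vlasov}.

Theorem~\ref{T:main} is proved by convex integration. The iteration follows Nash \cite{na}
and De Lellis and Sz\'ekelyhidi \cite{dls}, with $\T$ in the role of the Reynolds stress.
We also borrow the tubes of \cite{ds} and the use of concentration from \cite{bv,ms}. A
wave of amplitude $a/\lambda$ and frequency $\lambda$ removes a null dust of size $a^2$
from $\T$. If the wave is localized, it causes an indefinite error of size $a$, which is
resonant and cannot be removed by a corrector. We therefore concentrate the wave in small
packets, and we let five thin light beams of the kind found in \cite{bo} cross in each
packet. The beams have small mean density, but inside the packets they dominate the error.
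They also focus the wave so strongly that geometric optics would break down. The main new
idea is to use them as a wave guide: the wave is the ground state of the harmonic
oscillator they create, a Gaussian beam in the sense of \cite{ra}.

We emphasize that the common past of the solutions in Theorem~\ref{T:non} is itself
obtained by this construction. Uniqueness for smooth initial data, and uniqueness among
Lipschitz metrics, are left open.

\section{Notations and definitions}\label{S:not}

The signature is $(-,+,+,+)$. Greek indices range from $0$ to $3$ and capital Latin
indices from $1$ to $2$. We write $\xi^2=\xi\otimes\xi$ for a covector $\xi$, and
$S\star S'$ for a linear combination of contractions of $S\otimes S'$. We fix a Riemannian
reference metric $\tilde g$ on $N$, with connection $\tilde D$. Norms $\abs{\cdot}$ of
tensors and integrals over $N$ refer to $\tilde g$.

If $g$ is a smooth metric with connection $\nabla$ and $h$ is a small symmetric tensor,
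then
\begin{equation}\label{E:exp}
\Ric(g+h)=\Ric(g)+L(h)+Q(h)+C(h),
\end{equation}
where
\begin{equation}\label{E:lin}
2L(h)_{\alpha\beta}=\nabla^\gamma\nabla_\alpha h_{\beta\gamma}
+\nabla^\gamma\nabla_\beta h_{\alpha\gamma}-\Box h_{\alpha\beta}
-\nabla_\alpha\nabla_\beta\tr h.
\end{equation}
The term $Q(h)=h\star\nabla^2h+\nabla h\star\nabla h$ is a universal quadratic expression,
and $C(h)$ consists of terms $h\star h\star\nabla^2h$ and $h\star\nabla h\star\nabla h$
with coefficients depending smoothly on $g$ and $h$. Under a conformal change the scalar
curvature and the Ricci tensor transform according to
\begin{align}
R(\Omega^2g)&=\Omega^{-3}(\Omega R(g)-6\Box\Omega),\label{E:conf}\\
\Ric(\Omega^2g)&=\Ric(g)-2\Omega^{-1}\nabla^2\Omega+4\Omega^{-2}(d\Omega)^2
-(\Omega^{-1}\Box\Omega+\Omega^{-2}\Omega^\alpha\Omega_\alpha)g.\label{E:confric}
\end{align}

\begin{definition}
A \textit{patch} for a smooth metric $g$ is a relatively compact open subset of the interior
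of $N$ whose closure lies in a coordinate box with coordinates $(u,v,x^1,x^2)$ such that
\begin{equation}
k\equiv\pa_v=-\grad u\quad\text{and}\quad
q_{AB}\equiv g(\pa_A,\pa_B)\ge9\delta_{AB}.
\end{equation}
\end{definition}

In a patch $du$ is null, and
\begin{equation}\label{E:inv}
g^{uu}=g^{uA}=0,\qquad g^{uv}=-1,\qquad (g^{AB})=(q^{AB})=(q_{AB})^{-1}.
\end{equation}
Given an interior point $p$ and a null covector $\xi\ne0$ at $p$, there is a patch around
$p$ with $du(p)=\xi$. Indeed, solve the eikonal equation near $p$, choose flow box
coordinates for $-\grad u$, and multiply the $x^A$ by a small constant.

Let $U$ be a finite union of disjoint patches, $K\subset U$ compact, and let $t_1>0$ be
such that $U\subset\{t>t_1\}$. Let $\Lambda$ be a positive constant, $\ell$ a small
parameter, and
\begin{equation}
\lambda=\Lambda\ell^{-2}.
\end{equation}

\begin{definition}
A \textit{symbol} is a smooth function or tensor $F(p,y,\theta,\ell)$, defined for
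\[
p\in N,\quad y=(y^0,y')=(y^0,y^1,y^2)\in\R^3/\Z^3,\quad\theta\in\R/2\pi\Z,
\quad0\le\ell\le\ell_0,
\]
which is independent of $(y,\theta)$ for $p\notin K$. It represents the function or tensor
on $N$ obtained by inserting
\begin{equation}\label{E:ins}
y=\ell^{-1}(u,x^1,x^2),\qquad\theta=\lambda u.
\end{equation}
We write $O(\ell^m)$ for $\ell^m$ times a symbol, and $\av F$ for the mean value of $F$
with respect to $(y,\theta)$ at $\ell=0$.
\end{definition}

A partial derivative acts on symbols as
\begin{equation}\label{E:D}
\pa_\alpha+\ell^{-1}\mathcal D_\alpha+\lambda u_\alpha\pa_\theta,\qquad
\mathcal D_\alpha=u_\alpha\pa_{y^0}+x^A_\alpha\pa_{y^A}.
\end{equation}
All identities of tensor calculus hold for symbols, since they remain valid if arbitrary
constants are added to the phases in \eqref{E:ins}. In view of \eqref{E:inv},
\begin{equation}\label{E:fast}
k^\alpha\mathcal D_\alpha=0,\qquad
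g^{\alpha\beta}\mathcal D_\alpha\mathcal D_\beta=q^{AB}\pa_{y^A}\pa_{y^B}\equiv\Delta .
\end{equation}

\begin{lem}\label{L:weak}
The function represented by a symbol $F$ converges to $\av F$ weakly in
$L^2_{\mathrm{loc}}$, if $\ell$ tends to zero.
\end{lem}

\begin{proof}
Expand $F|_{\ell=0}$ in a Fourier series with respect to $(y,\theta)$. After inserting
\eqref{E:ins}, each non-constant mode has a phase which is linear in $(u,x^1,x^2)$ and whose
frequency tends to infinity. Now apply the Riemann-Lebesgue lemma.
\end{proof}

\section{The wave guide}\label{S:guide}

In this and the next two sections $g$ is a subsolution with scalar curvature $R$, $U$ is
a finite union of disjoint patches, and $A\in C^\infty_c(U)$ satisfies
\begin{equation}\label{E:pos}
\T(g)-A^2du^2>0.
\end{equation}
We want to remove the term $A^2du^2$ from $\T(g)$. Choose $\zeta\in C_c^\infty(U)$ with
$0\le\zeta\le1$ and $\zeta=1$ on $\supp A$, and let $K=\supp\zeta$.

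There are three small parameters $\delta$, $r$, $\ell$, which will be fixed in this order.
We set
\begin{equation}\label{E:par}
d=r^{5/4},\qquad\Lambda=\frac r{d^2\sqrt{5\delta}}.
\end{equation}
In Sections \ref{S:guide} and \ref{S:wave} constants $c$ are independent of $r$ and $\ell$,
whereas the symbols hidden in $O(\ell^m)$ may depend on $r$.

Let $\eta$ be a smooth non-increasing function on $[0,\infty)$, equal to $1$ on
$[0,\frac12]$ and vanishing near $[1,\infty)$. Let $\kappa$ be a smooth non-decreasing
function with $\kappa(s)=2s^2$ for $s\le1$ and $\kappa(s)=4$ for $s\ge2$. Define
\begin{equation}
f(\varrho)=\int_\varrho^\infty\eta(s)\kappa(s/r)\frac{ds}s .
\end{equation}
The Laplacian of $f$, viewed as a radial function in the plane, equals
$-\varrho^{-1}\frac d{d\varrho}(\eta(\varrho)\kappa(\varrho/r))$. Hence
\begin{equation}\label{E:f}
\Delta f\le c_0\quad\text{everywhere},\qquad
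f=f(0)-\frac{\varrho^2}{r^2},\quad\Delta f=-\frac4{r^2}\quad\text{for }\varrho\le r,
\end{equation}
with an absolute constant $c_0$, and $f=0$ for $\varrho\ge1$.

Let $n_0,\dots,n_4$ be the vectors $(0,0)$, $\pm(1,0)$, $\pm(0,1)$, and let $l_j$ be the
unique null vector field with
\begin{equation}
du(l_j)=1,\qquad dx^A(l_j)=n_j^A .
\end{equation}
We identify $l_j$ with a covector field by means of $g$. Then $l_j(k)=-1$. The $l_j$ span
the tangent space, because $l_1+l_2-2l_0=q_{11}k$. Thus $\sum_jl_j^2$ is positive definite.

Let $\varrho_j$ be the distance of $y'-n_jy^0$ from $\Z^2$, measured with the constant
metric $q_{AB}(p)$. The unit discs around the lattice points are disjoint, hence
$f(\varrho_j)$ is a symbol on $U$. The five light beams are given by
\begin{equation}
H_1=\delta\zeta\sum_{j=0}^4f(\varrho_j)\,l_j^2 .
\end{equation}

They cross in the \textit{packet}
\begin{equation}
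\mathcal P=\{(p,y)\colon p\in\supp A,\ \varrho_0\le\tfrac r2,\ \abs{y^0}\le d\},
\end{equation}
where $y^0$ is represented in $[-\frac12,\frac12]$. If $r$ is small, then $\varrho_j\le r$
in $\mathcal P$ for all $j$. Since $\sum n_j=0$, we deduce from \eqref{E:f} that in
$\mathcal P$
\begin{equation}\label{E:well}
H_1(k,k)=\delta\big\{5f(0)-r^{-2}\big(5\varrho_0^2+2(q_{11}+q_{22})(y^0)^2\big)\big\}.
\end{equation}

The amplitude of the wave will be
\begin{equation}\label{E:psi}
\psi=c_rA(\det q)^{1/4}\,e^{-\varrho_0^2/2d^2}\,\eta(2\varrho_0/r)\,\eta(\abs{y^0}/d),
\end{equation}
where the constant $c_r>0$ is determined by
\begin{equation}\label{E:norm}
\av{\psi^2}=2A^2 .
\end{equation}
This is possible, since the factor $(\det q)^{1/4}$ compensates for the dependence of
$\varrho_0$ on $p$, and we have $c_r\le cd^{-3/2}$. The function $\psi$ is supported in
$\mathcal P$. Differentiating with respect to the coordinate $v$ of $p$ we have
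$\abs{\pa_v\varrho_0^2}\le c\varrho_0^2$, and therefore
\begin{equation}\label{E:psiest}
\abs\psi+\abs{\pa_v\psi}\le cd^{-3/2}.
\end{equation}

Choose orthonormal spacelike covector fields $e^1,e^2$ in $U$ which are orthogonal to $dt$
and $du$. Denote the mean value with respect to $y'$ by a bar, and let $F_1(p,y)$ and
$F_2(p,y^0)$ be the solutions of
\begin{equation}
\Delta F_1=\overline{\psi^2}-\psi^2,\qquad
\pa_{y^0}^2F_2=A^2-\tfrac12\overline{\psi^2}
\end{equation}
with mean value zero in $y'$ resp.\ $y^0$. The second equation is solvable in view of
\eqref{E:norm}. Both functions vanish where $A$ does. Set
\begin{equation}
H_2=F_1du^2+F_2\big((e^1)^2+(e^2)^2\big),\qquad g'=g+\ell^2(H_1+H_2),
\end{equation}
and observe that $H_2(k,k)=0$.

\begin{lem}\label{L:guide}
The Christoffel symbols of $g'$ and $g$ differ by $O(\ell)$. The curvature tensor of $g'$
is $O(1)$, its covariant derivative is $O(\ell^{-1})$, and
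\begin{equation}\label{E:ricprime}
\Ric(g')=\Ric(g)-\tfrac12\delta\zeta\sum_j\Delta f(\varrho_j)\,l_j^2
+(\tfrac12\psi^2-A^2)\,du^2+O(\ell).
\end{equation}
\end{lem}

\begin{proof}
The first claims follow from \eqref{E:D}, since $H=H_1+H_2$ is independent of $\theta$.
Moreover, up to $O(\ell)$, the difference $\Ric(g')-\Ric(g)$ is obtained by applying
\eqref{E:lin} to $H$ with $\nabla$ replaced by $\mathcal D$.

The tensors $f(\varrho_j)l_j^2$ and $F_1du^2$ are trace-free, and their
$\mathcal D$-divergence vanishes, because
\begin{equation}
l_j^\alpha\mathcal D_\alpha f(\varrho_j)=(\pa_{y^0}+n_j^A\pa_{y^A})f(\varrho_j)=0
\end{equation}
and $k^\alpha\mathcal D_\alpha=0$. By \eqref{E:fast} they contribute
$-\frac12\Delta f(\varrho_j)l_j^2$ resp.\ $-\frac12\Delta F_1du^2$. The remaining part of
$H_2$ depends only on $y^0$ and annihilates $k$. Only its trace $2F_2$ contributes, namely
$-\pa_{y^0}^2F_2\,du^2$.
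\end{proof}

\section{The gravitational wave}\label{S:wave}

In this section $\nabla$, $\Box'$ and $\Rm$ refer to $g'$, and indices are raised with
$g'$. We first construct an approximate solution of the scalar wave equation. For
$\abs{y^0}<\frac12$ let $S=S(p,y^0)$ be a real solution of
\begin{equation}\label{E:S}
2\pa_vS=\frac2{\Lambda d^2}-\Lambda\delta\big\{5f(0)-2r^{-2}(q_{11}+q_{22})(y^0)^2\big\},
\end{equation}
obtained by integration in the coordinate box of each patch, and define
\begin{equation}
a=\psi e^{iS},\qquad\varphi=\lambda^{-3}ae^{i\theta}.
\end{equation}
Since $a$ is independent of $\theta$, we have
\begin{equation}\label{E:dphi}
\nabla^m\varphi=\lambda^{m-3}\big(ae^{i\theta}(i\,du)^{\otimes m}+O(\ell)\big)
\qquad\forall\,m\ge0.
\end{equation}

\begin{lem}\label{L:scalar}
There is a function $B=B(p,y)$, supported in $\mathcal P$, such that
\begin{equation}
\Box'\varphi=\lambda^{-2}(Be^{i\theta}+O(\ell)),\qquad\abs B\le cd^{-3/2}.
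\end{equation}
\end{lem}

\begin{proof}
We have
\begin{equation}
e^{-i\theta}\Box'(ae^{i\theta})=-\lambda^2g'(du,du)a+2i\lambda g'(du,da)
+i\lambda a\Box'u+\Box'a .
\end{equation}
From \eqref{E:inv}, \eqref{E:fast} and Lemma~\ref{L:guide} we infer
\begin{equation}
\begin{aligned}
g'(du,du)&=-\ell^2H_1(k,k)+O(\ell^4),&\qquad g'(du,da)&=-\pa_va+O(\ell),\\
\Box'u&=\Box_gu+O(\ell),&\Box'a&=\ell^{-2}(\Delta a+O(\ell)).
\end{aligned}
\end{equation}
Since $\lambda\ell^2=\Lambda$ and $S$ is independent of $y'$, the claimed expansion holds
with
\begin{equation}
Be^{-iS}=\big(\Lambda H_1(k,k)+2\pa_vS\big)\psi+\Lambda^{-1}\Delta\psi
+i(\psi\Box_gu-2\pa_v\psi).
\end{equation}
The imaginary part is estimated by \eqref{E:psiest}. In view of \eqref{E:well},
\eqref{E:S} and the relation $5\Lambda^2\delta r^{-2}=d^{-4}$, the real part equals
\begin{equation}
\Lambda^{-1}\big\{\Delta\psi-(\varrho_0^2d^{-4}-2d^{-2})\psi\big\}.
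\end{equation}
The Gaussian in \eqref{E:psi} is annihilated by the operator in braces. Thus only terms with
derivatives of $\eta(2\varrho_0/r)$ remain. They are supported in $\{\varrho_0\ge r/4\}$
and bounded by
\begin{equation}
c\Lambda^{-1}d^{-3/2}d^{-2}e^{-r^2/32d^2}\le cd^{-3/2}r^{-1}e^{-r^{-1/2}/32}\le cd^{-3/2}.
\qedhere
\end{equation}
\end{proof}

We turn $\varphi$ into a circularly polarized gravitational wave by using it as a Hertz
potential, cf.\ \cite{pe}. Let $\mu=e^1+ie^2$, and let $\nu$ be the null covector field
which is orthogonal to $e^1,e^2$ and satisfies $\nu(k)=1$. Express $\mu$ and $\nu$ in a
$g$-orthonormal coframe, orthonormalize this coframe with respect to $g'$, and let
$\mu',\nu'$ be the covectors with the same components in the new coframe. They are null and
orthogonal for $g'$, and they differ from $\mu,\nu$ by $\ell^2$ times a symbol independent
of $\theta$. Set
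\begin{equation}
Z=\mu'\otimes\nu'-\nu'\otimes\mu',\qquad
W_{\alpha\gamma\beta\delta}=Z_{\alpha\gamma}Z_{\beta\delta},\qquad
h_{\alpha\beta}=\RE(W_{\alpha\gamma\beta\delta}\nabla^\gamma\nabla^\delta\varphi).
\end{equation}
The tensor $h$ is symmetric and trace-free for $g'$, since
$Z_{\alpha\gamma}Z^\alpha{}_\delta=0$. Furthermore,
\begin{equation}\label{E:W}
\nabla W=W_1+O(\ell),\qquad\nabla^2W=O(1),
\end{equation}
where $W_1$ is a tensor field on $U$ which depends neither on $r$ nor on $(y,\theta)$. From
\eqref{E:dphi} we obtain
\begin{equation}\label{E:h}
h=-\lambda^{-1}\big(\RE(ae^{i\theta}\mu^2)+O(\ell)\big).
\end{equation}

\begin{lem}\label{L:wave}
The metric $\hat g=g'+h$ satisfies
\begin{equation}\label{E:richat}
\Ric(\hat g)=\Ric(g)-A^2du^2-\tfrac12\delta\zeta\sum_j\Delta f(\varrho_j)\,l_j^2
+\RE(Xe^{i\theta})+O(\ell),
\end{equation}
where the tensor $X=X(p,y)$ is supported in $\mathcal P$ and
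\begin{equation}\label{E:X}
\abs X\le cd^{-3/2}.
\end{equation}
Moreover, $R(\hat g)=R+O(\ell)$.
\end{lem}

\begin{proof}
We apply \eqref{E:exp} to $g'$ and $h$.

\textit{The linear term.} Expand \eqref{E:lin} by the product rule. Terms containing
$\nabla^2W\star\nabla^2\varphi$ are $O(\ell^2)$. Interchanging derivatives in
$\nabla^4\varphi$ produces terms $\Rm\star\nabla^2\varphi+\nabla\Rm\star\nabla\varphi$, and
in $\nabla^3\varphi$ terms $\Rm\star\nabla\varphi$. These are $O(\ell^2)$ as well, by
Lemma~\ref{L:guide} and \eqref{E:dphi}. Hence we may treat $\nabla^3\varphi$ and
$\nabla^4\varphi$ as totally symmetric.

In the two divergence terms of \eqref{E:lin}, the part with four derivatives on $\varphi$
then vanishes, because two of them are contracted with an antisymmetric pair of indices of
$W$. Since $\tr h=0$, we conclude
\begin{equation}
L(h)_{\alpha\beta}=\RE\big(-\tfrac12W_{\alpha\gamma\beta\delta}
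\nabla^\gamma\nabla^\delta\Box'\varphi
+(\nabla W\star\nabla^3\varphi)_{\alpha\beta}\big)+O(\ell^2).
\end{equation}
By Lemma~\ref{L:scalar}, \eqref{E:dphi} and \eqref{E:W} this equals
$\RE(Xe^{i\theta})+O(\ell)$ with
\begin{equation}
X=\tfrac12B\mu^2+a\,W_1\star du^{\otimes3},
\end{equation}
and \eqref{E:X} follows from \eqref{E:psiest}.

The trace of $L(h)$ is $\nabla^\alpha\nabla^\beta h_{\alpha\beta}$. Here every term with
three or four derivatives on $\varphi$ contains a contraction of two of them with one of
the antisymmetric pairs $\alpha\gamma$, $\beta\delta$. Therefore $\tr L(h)=O(\ell^2)$, and
$\RE(Xe^{i\theta})$ is trace-free for $g$.

\textit{The nonlinear terms.} We have $C(h)=O(\ell^2)$. In $Q(h)$ we may, up to $O(\ell)$,
replace $h$ by its leading part in \eqref{E:h}, $g'$ by $g$, and $\nabla$ by
$\lambda\,du\,\pa_\theta$. Thus $Q(h)$ can be read off from the plane wave
$-2\,du\,dv+G_{AB}(u)dx^Adx^B$, whose Ricci tensor is
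\begin{equation}
\big\{-\tfrac12\tr(G^{-1}\ddot G)+\tfrac14\tr(G^{-1}\dot GG^{-1}\dot G)\big\}du^2 .
\end{equation}
For $G=I+h$ the quadratic part is $\{\frac12\tr(h\ddot h)+\frac14\tr(\dot h^2)\}du^2$. For
the circularly polarized wave \eqref{E:h} we have $\tr(h\ddot h)=-2\psi^2$ and
$\tr(\dot h^2)=2\psi^2$. Hence
\begin{equation}
Q(h)=-\tfrac12\psi^2du^2+O(\ell).
\end{equation}

Together with \eqref{E:ricprime} this proves \eqref{E:richat}. The three explicit terms
which are added to $\Ric(g)$ are trace-free for $g$, and $\hat g=g+O(\ell^2)$. This yields
the last claim.
\end{proof}

\begin{cor}\label{C:pos}
The parameters $\delta$ and $r$ can be fixed such that
\begin{equation}
\T_0=\T(g)-A^2du^2-\tfrac12\delta\zeta\sum_j\Delta f(\varrho_j)\,l_j^2+\RE(Xe^{i\theta})
\end{equation}
is positive definite for all $(p,y,\theta)$. Its mean value is
\begin{equation}\label{E:mean}
\av{\T_0}=\T(g)-A^2du^2 .
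\end{equation}
\end{cor}

\begin{proof}
In view of \eqref{E:pos} we can choose $\delta$ so small that
\begin{equation}
\T(g)-A^2du^2-\tfrac12c_0\delta\zeta\sum_jl_j^2>0.
\end{equation}
By \eqref{E:f}, $\T_0$ is then positive definite outside $\mathcal P$, for every $r$. In
$\mathcal P$ we have
\begin{equation}
\T_0\ge2\delta r^{-2}\sum_jl_j^2-cd^{-3/2}\tilde g ,
\end{equation}
and this is positive definite for all small $r$, since $d^{-3/2}=r^{-15/8}$. The last two
terms of $\T_0$ have mean value zero, which proves \eqref{E:mean}.
\end{proof}

\section{Correction of the scalar curvature}\label{S:scal}

The waves only change the trace-free part of the Ricci tensor, so an error in the scalar
curvature could not be removed at a later stage. We therefore correct it exactly. From now
on $\delta$ and $r$ are fixed, and constants are independent of $\ell$.

\begin{lem}\label{L:scal}
For small $\ell$ there is a smooth metric $\check g$ on $N$, equal to $g$ in $\{t\le t_1\}$,
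such that $R(\check g)=R$ and
\begin{equation}\label{E:corr}
\abs{\check g-\hat g}+\abs{\tilde D(\check g-\hat g)}
+\abs{\Ric(\check g)-\Ric(\hat g)}\le c\ell .
\end{equation}
\end{lem}

\begin{proof}
\textit{First step: approximate solution.} Call a symbol $\gamma$ \textit{admissible}, if
it equals $g$ in $\{t\le t_1\}$, if $\Ric(\gamma)=O(1)$, and if
\begin{equation}
\gamma=g+\ell\gamma_1+\ell^2\gamma_2
\end{equation}
with symbols $\gamma_1,\gamma_2$, where $\gamma_1$ is independent of $(y,\theta)$. The
metric $\hat g$ is admissible. The Christoffel symbols of an admissible metric satisfy
\begin{equation}\label{E:chr}
\varGamma(\gamma)=\varGamma(g)+\varGamma_0+O(\ell),\qquad
\pa\varGamma(\gamma)=\lambda\big(du\otimes\pa_\theta\varGamma_0+O(\ell)\big),
\end{equation}
where $\varGamma_0$ is linear in $\pa_\theta\gamma_2|_{\ell=0}$, with coefficients
depending only on $p$. In particular, $\varGamma_0$ has mean value zero with respect to
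$\theta$ and vanishes for $p\notin K$.

Suppose that $\gamma$ is admissible and that, for some $m\ge1$,
\begin{equation}\label{E:order}
R(\gamma)=R+\ell^ms(p,y,\theta)+O(\ell^{m+1}).
\end{equation}
We shall remove $s$ by three modifications. Each of them preserves admissibility and
changes $\gamma$, its first derivatives and its Ricci tensor by $O(\ell^m)$.

(a) Let $w=w(p)$ be the solution of the linear wave equation
\begin{equation}
6\Box_gw+2Rw=\av s
\end{equation}
which vanishes in $\{t\le t_1\}$, and replace $\gamma$ by $(1+\ell^mw)^2\gamma$. By
\eqref{E:conf} and \eqref{E:chr}, $s$ is replaced by $s-\av s+\varGamma_0\star dw$, and by
\eqref{E:confric} the Ricci tensor changes by $O(\ell^m)$. Hence we may assume $\av s=0$.
Then $s$ vanishes for $p\notin K$.

(b) Define the tensor $P$ by
\begin{equation}
P^{\alpha\beta}=\tilde g^{\alpha\beta}
-\tfrac13g_{\gamma\delta}\tilde g^{\gamma\delta}g^{\alpha\beta},
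\quad\text{so that}\quad
P^{\alpha\beta}-(\tr_gP)g^{\alpha\beta}=\tilde g^{\alpha\beta},
\end{equation}
and lower its indices with $g$. Add $\chi=\ell^{m+2}F(p,y)P$ to $\gamma$. In view of
\eqref{E:chr}, the second covariant derivatives of $\chi$ with respect to $\gamma$ are
\begin{equation}
\nabla^2\chi=\ell^m\big(\mathcal D^2F\otimes P
+FP\star du\star\pa_\theta\varGamma_0+O(\ell)\big),
\end{equation}
and $Q(\chi)+C(\chi)=O(\ell^{2m+2})$. Thus the Ricci tensor changes by $O(\ell^m)$. The
scalar curvature changes by
$\nabla^\alpha\nabla^\beta(\chi_{\alpha\beta}-\tr\chi\,\gamma_{\alpha\beta})+O(\ell^{m+2})$,
i.e., $s$ changes by
\begin{equation}
\tilde g^{\alpha\beta}\mathcal D_\alpha\mathcal D_\beta F
\end{equation}
plus a term with mean value zero in $\theta$. For fixed $p$ this operator is elliptic on
$\R^3/\Z^3$ with constant coefficients. Since $\av s=0$, we can choose $F$, vanishing for
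$p\notin K$, such that the new $s$ has mean value zero in $\theta$.

(c) Add $\ell^{m+4}F(p,y,\theta)P$ to $\gamma$. The same computation shows that the Ricci
tensor changes by $O(\ell^m)$ and that $s$ changes by $\Lambda^2\abs{du}^2\pa_\theta^2F$.
Hence $s$ can be removed altogether.

Starting with $\hat g$ and applying this procedure for $m=1,\dots,6$, we obtain an
admissible $\gamma$ which satisfies \eqref{E:corr} and $R(\gamma)=R+O(\ell^7)$.

\textit{Second step: exact solution.} By \eqref{E:conf}, the metric
$\check g=(1+w)^2\gamma$ has scalar curvature $R$, if
\begin{equation}\label{E:semi}
6\Box_\gamma w=(R(\gamma)-R)(1+w)-R(2w+3w^2+w^3).
\end{equation}
We solve this equation with $w=0$ in $\{t\le t_1\}$. On $[t_1,T]\times\so$ the slices are
uniformly spacelike for $\gamma$, and
\begin{equation}
\abs{\tilde D^{j+1}\gamma}\le c\ell^{-2j},\qquad
\abs{\tilde D^j(R(\gamma)-R)}\le c\ell^{7-2j},\qquad0\le j\le3.
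\end{equation}
In particular, $\gamma$ is bounded in $C^1$, so the constant in the basic energy inequality
for $\Box_\gamma$ is independent of $\ell$. Let $e_j(t)$ be the sum of the $L^2$-norms,
on the slice of time $t$, of all spacetime derivatives of $w$ of order at most $j+1$. As
long as $\norm w_{C^2}\le\frac12$, differentiating \eqref{E:semi} up to three times and
applying the energy inequality gives
\begin{equation}
e_j(t)\le c\int_{t_1}^t\Big(e_j+\sum_{i=1}^j\ell^{-2i}e_{j-i}+\ell^{7-2j}\Big),
\qquad0\le j\le3.
\end{equation}
Gronwall's lemma and induction yield $e_j\le c\ell^{7-2j}$. By the Sobolev inequality on
$\so$,
\begin{equation}
\norm w_{C^2}\le c\sup e_3\le c\ell .
\end{equation}
For small $\ell$ this improves the assumed bound, so the solution exists and is smooth up
to $t=T$. Since the Christoffel symbols of $\gamma$ are bounded, \eqref{E:corr} follows from
\eqref{E:confric}.
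\end{proof}

\section{Convergence of the iteration}\label{S:conv}

For a subsolution $g$ define
\begin{equation}
E(g)=\int_N\tilde g^{\alpha\beta}\T(g)_{\alpha\beta}.
\end{equation}
Since $\T(g)$ is positive definite, $E(g)$ dominates its $L^1$-norm.

Let $g_0$ be the subsolution in Theorem~\ref{T:main}. Multiplying $\tilde g$ by a function
which decays fast enough as $t\to0$, we may assume $E(g_0)<\infty$. Fix a positive
continuous function $\epsilon_0$ on $(0,T]$ so small that all continuous symmetric tensors
$g$ with $\abs{g-g_0}\le\epsilon_0(t)$ are metrics, and let $\mathcal G$ be the set of these
metrics. By compactness there is a positive continuous function $\varkappa$ on $N$ such that
\begin{equation}\label{E:kappa}
4\varkappa\abs e^4\le1
\end{equation}
for every $g\in\mathcal G$ and every $g$-unit covector $e$ which is $g$-orthogonal to $dt$.

\begin{prop}\label{P:step}
Let $g\in\mathcal G$ be a subsolution with $E(g)<\infty$, and let $\epsilon$ be a positive
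continuous function on $(0,T]$. Then there is a subsolution $\check g$, with the same scalar
curvature as $g$, such that
\begin{gather}
\norm{\check g-g}_{\omega,t}\le\epsilon(t)\qquad\forall\,0<t\le T,\label{E:s1}\\
E(\check g)\le\tfrac{19}{20}E(g),\label{E:s2}\\
\int_N\varkappa\abs{\tilde D(\check g-g)}^2\le3E(g).\label{E:s3}
\end{gather}
If finitely many such $g$ coincide in $\{t\le t_0\}$, then the corresponding $\check g$ can
be chosen to coincide there.
\end{prop}

\begin{proof}
Write $\tau=\tilde g^{\alpha\beta}\T(g)_{\alpha\beta}$. At a given point the positive
definite form $\T(g)$ and $g$ can be diagonalized simultaneously. Since $\T(g)$ is
trace-free, there are a $g$-orthonormal coframe $(\xi^\alpha)$ and numbers $p_i>0$ such that
\begin{equation}
\T(g)=\sum_{i=1}^3p_i\big((\xi^0)^2+(\xi^i)^2\big)
=\sum_{i=1}^3\tfrac12p_i\big((\xi^0+\xi^i)^2+(\xi^0-\xi^i)^2\big).
\end{equation}
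This is a sum of six squares of null covectors. Taking half of the largest term, we find a
null covector $\xi$ with $\T(g)-\xi^2>0$ and $\abs\xi^2\ge\tau/12$. Hence every interior
point lies in a patch in which
\begin{equation}
\T(g)-du^2>0\quad\text{and}\quad\abs{du}^2\ge\tau/13 .
\end{equation}

By the inner regularity of the finite measure with density $\tau$, there are finitely many
disjoint compact sets, each contained in one of these patches, which together carry three
quarters of $E(g)$. Shrink the patches so that they become disjoint, let $U$ be their union,
and choose $A\in C_c^\infty(U)$ with $0\le A\le1$ and $A=1$ on the compact sets. Then
\eqref{E:pos} holds and
\begin{equation}\label{E:gain}
\tfrac3{52}E(g)\le\int_NA^2\abs{du}^2\le E(g).
\end{equation}

Let $\check g$ be the metric of Lemma~\ref{L:scal}. It equals $g$ outside the compact set
$[t_1,T]\times\so$, and on this set Lemma~\ref{L:wave} and \eqref{E:corr} give
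\begin{equation}
\abs{\T(\check g)-\T_0}\le c\ell .
\end{equation}
By Corollary~\ref{C:pos}, $\check g$ is a subsolution for small $\ell$. By
Lemma~\ref{L:weak} and \eqref{E:mean},
\begin{equation}
\lim_{\ell\to0}E(\check g)=E(g)-\int_NA^2\abs{du}^2\le\tfrac{49}{52}E(g),
\end{equation}
which proves \eqref{E:s2}.

From \eqref{E:h} and \eqref{E:corr} we deduce
\begin{equation}
\abs{\check g-g}\le c\ell,\qquad
\abs{\tilde D(\check g-g)}\le\abs\psi\,\abs\mu^2\abs{du}+c\ell .
\end{equation}
Since $\omega$ is concave, $\min(\ell,s)/\omega(s)\le\ell/\omega(\ell)$ for all $s>0$, and
the right-hand side tends to zero with $\ell$. This yields \eqref{E:s1}. Moreover,
$\varkappa\abs\mu^4\le1$ by \eqref{E:kappa}. Using Lemma~\ref{L:weak}, \eqref{E:norm} and
\eqref{E:gain} we obtain
\begin{equation}
\limsup_{\ell\to0}\int_N\varkappa\abs{\tilde D(\check g-g)}^2
\le2\int_NA^2\abs{du}^2\le2E(g),
\end{equation}
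hence \eqref{E:s3}.

To prove the last claim, select the compact sets and the patches separately in $\{t<t_0\}$
and in $\{t>t_0\}$, covering three quarters of the measure of each part. In $\{t<t_0\}$ make
the same choices for all metrics. The parameters $\delta,r,\ell$ only have to be small, in
this order, so they can be chosen to be the same too. Every operation in Sections
\ref{S:guide}--\ref{S:scal} either takes place inside one patch or consists in solving a
wave equation towards the future. Therefore the restriction of $\check g$ to $\{t\le t_0\}$
is determined by the data in this region.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We may decrease $\epsilon$ so that $\norm{g-g_0}_{\omega,t}\le\epsilon(t)$ for all $t$
implies $g\in\mathcal G$. Applying Proposition~\ref{P:step} inductively, we obtain
subsolutions $g_j\in\mathcal G$ with scalar curvature $R$ such that
\begin{gather}
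\norm{g_{j+1}-g_j}_{\omega,t}\le2^{-j-1}\epsilon(t),\qquad
E(g_j)\le(\tfrac{19}{20})^jE(g_0),\\
\int_N\varkappa\abs{\tilde D(g_{j+1}-g_j)}^2\le3(\tfrac{19}{20})^jE(g_0).
\end{gather}
Hence the $g_j$ converge locally uniformly and strongly in $H^1_{\mathrm{loc}}$ to a metric
$g_*\in\mathcal G$, which satisfies \eqref{E:close} and (ii).

The Christoffel symbols converge strongly in $L^2_{\mathrm{loc}}$. In view of \eqref{E:ric},
$\Ric(g_j)$ converges to $\Ric(g_*)$ in the sense of distributions. On the other hand,
\begin{equation}
\Ric(g_j)=\T(g_j)+\tfrac14Rg_j,
\end{equation}
and $\T(g_j)$ tends to zero in $L^1$. This proves \eqref{E:weak}.

For (iii) choose $\tilde g$ and $\varkappa$ for all the given subsolutions at once, let
$\mathcal G$ be the union of their neighbourhoods, and use the last claim of
Proposition~\ref{P:step} at every stage.
\end{proof}

\section{Non-uniqueness}\label{S:non}

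Let $N=(0,3]\times T^3$. Given $\beta\in C_c^\infty((1,2))$, let $Y$ be the solution of
\begin{equation}\label{E:Y}
\ddot Y+2\dot\beta^2Y=0,\qquad Y(t)=t\quad\text{for }t\le1,
\end{equation}
and consider the metric
\begin{equation}
g_\beta=-dt^2+Y\big(e^{2\beta}(dx^2+dy^2)+e^{-4\beta}dz^2\big).
\end{equation}
Its scalar curvature equals $3\ddot Y/Y+6\dot\beta^2=0$. For $\beta=0$ this is the radiation
filled Friedmann metric, which is a subsolution. Hence $g_\beta$ is a subsolution, if
$\beta$ is small in $C^2$. We fix such a $\beta\not\equiv0$.

\begin{proof}[Proof of Theorem~\ref{T:non}]
For a continuous metric $g$ on $N$ let $\operatorname{dist}_g(p)$ be the supremum of the
lengths of causal curves from $\{t=1\}$ to $p$, and let $V(g)$ be the volume of the set
$\{t>1,\ \operatorname{dist}_g<1\}$. For the metrics $g_\beta$ and $g_0$ we have
$\operatorname{dist}=t-1$, and thus
\begin{equation}
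V(g_\beta)=\abs{T^3}\int_1^2Y^{3/2}<\abs{T^3}\int_1^2t^{3/2}=V(g_0),
\end{equation}
because \eqref{E:Y} implies $Y\le t$ and $Y(2)<2$.

Suppose that $g$ differs from one of these metrics by at most $\epsilon$ in
$[1,3]\times T^3$. Then
\begin{equation}
(1-c\epsilon)(t-1)\le\operatorname{dist}_g\le(1+c\epsilon)(t-1).
\end{equation}
The lower bound is obtained from the $t$-lines, and the upper bound from the reverse
Cauchy-Schwarz inequality, since $\abs{g(dt,dt)+1}\le c\epsilon$. Hence $V(g)$ differs from
$V(g_\beta)$ resp.\ $V(g_0)$ by at most $c\epsilon$.

Now apply Theorem~\ref{T:main}\,(iii) to $g_0$ and $g_\beta$, with $t_0=1$, with
$\omega(s)=s\log\frac1s$ near zero, and with $\epsilon$ sufficiently small.
\end{proof}

The same example shows that the analogue of Burnett's conjecture is false for weak
solutions.

\begin{prop}\label{P:vlasov}
The metric $g_\beta$ is a limit of weak vacuum solutions, locally uniformly and weakly in
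$H^1_{\mathrm{loc}}$. Its Einstein tensor is not the stress-energy tensor of a massless
Vlasov field, even if the particle distribution is allowed to be a measure.
\end{prop}

\begin{proof}
The first claim follows from Theorem~\ref{T:main}\,(i), (ii). Suppose there were such a
Vlasov field. The covariant spatial components $p_i$ of the momentum are constant along
geodesics. Hence, after averaging over $T^3$, the particles are described by a measure $m$
on the space of these components which is independent of $t$, and
\begin{equation}
Y^{3/2}T^i_j=\int\frac{g^{ik}p_kp_j}{(g^{kl}p_kp_l)^{1/2}}\,dm(p).
\end{equation}
Since the energy is finite, $T^1_1+T^2_2-2T^3_3=Y^{-2}\Phi(\beta)$ with a smooth function
$\Phi$. The corresponding combination of the Einstein equations reads
\begin{equation}
6\big(\ddot\beta+\tfrac32Y^{-1}\dot Y\dot\beta\big)=Y^{-2}\Phi(\beta).
\end{equation}
As $\beta$ vanishes for $t\le1$, we have $\Phi(0)=0$. The uniqueness theorem for ordinary
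differential equations then implies $\beta\equiv0$, a contradiction.
\end{proof}

\section{Transition from big crunch to big bang}\label{S:trans}

By \cite[Definition 0.1]{cg:arw}, the metric of a four-dimensional ARW space has the form
$e^{2f(t)}\bar g$ near the singularity. Here $\bar g$ converges with all derivatives to a
product metric $-dt^2+\sigma$, $\abs{f'}$ tends to infinity, and
$f''+\tilde\gamma\abs{f'}^2$ is bounded for some constant $\tilde\gamma>0$.

\begin{lem}\label{L:arw}
An ARW space is a subsolution near its singularity. In particular, it is never a vacuum
spacetime.
\end{lem}

\begin{proof}
From \eqref{E:confric} with $\Omega=e^f$ we deduce that $\T$ differs from
\begin{equation}
2(\abs{f'}^2-f'')\big(dt^2-\tfrac14\bar g(dt,dt)\,\bar g\big)
\end{equation}
by a term bounded by $c\abs{f'}$. Hence $\abs{f'}^{-2}\T$ converges uniformly to the
positive definite form $\frac12(1+\tilde\gamma)(3dt^2+\sigma)$.
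\end{proof}

Thus Theorem~\ref{T:main} applies to every ARW end, after reversing the time direction if
necessary. If the convergence of the conformal metric is only required in H\"older norms,
the second assertion of the lemma fails for weak solutions, whatever the limit metric is.

\begin{thm}\label{T:trans}
Let $\sigma$ be a smooth Riemannian metric on a closed three-manifold $\so$. Then there are
$T>0$ and a Lorentzian metric $\bar g$ on $[-T,T]\times\so$, H\"older continuous with every
exponent less than one, such that
\begin{equation}
\bar g=-dt^2+\sigma\qquad\text{on }\{t=0\}
\end{equation}
and such that $t^2\bar g$ is a weak vacuum solution in $\{t<0\}$ and in $\{t>0\}$. The
hypersurface $\{t=0\}$ is an isotropic big crunch for the first region and an isotropic big
bang for the second.
\end{thm}

\begin{proof}
On the product $(\R\times\so,-dt^2+\sigma)$ solve the linear wave equation
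\begin{equation}
6\Box\Omega=R(\sigma)\Omega,\qquad\Omega=0,\quad\pa_t\Omega=1\quad\text{on }\{t=0\}.
\end{equation}
The function $\Omega/t$ is smooth and equals $1$ on $\{t=0\}$. For small $t>0$ the metric
$g=\Omega^2(-dt^2+\sigma)$ has vanishing scalar curvature by \eqref{E:conf}, and
\eqref{E:confric} yields
\begin{equation}
\lim_{t\to0}t^2\Ric(g)=3dt^2+\sigma
\end{equation}
uniformly. Hence $g$ is a subsolution on $(0,T]\times\so$, if $T$ is small.

Apply Theorem~\ref{T:main} with $\epsilon(t)=t^5$ and $\omega(s)=s\log\frac1s$ near zero.
For $0<\alpha<1$ the $C^{0,\alpha}$-norm of $t^{-2}(g_*-g)$ on $[\frac s2,s]\times\so$ is
then at most $c_\alpha s^2$. Summing over dyadic intervals, we conclude that
\begin{equation}
\bar g=t^{-2}g_*=(\Omega/t)^2(-dt^2+\sigma)+t^{-2}(g_*-g)
\end{equation}
extends to $[0,T]\times\so$ in class $C^{0,\alpha}$, with boundary values $-dt^2+\sigma$.
These boundary values are invariant under $t\mapsto-t$, so $\bar g$ extends to
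$[-T,T]\times\so$ by reflection.
\end{proof}

\begin{rem}
(i) As in \cite{cg:arw}, the physical metric degenerates at $t=0$, and no field equation
is asserted on this hypersurface. What crosses the singularity is the conformal metric.

(ii) A big crunch does not determine the universe which follows it. In conformal time
$\tau=2\sqrt t$ both metrics of Section~\ref{S:non} equal
$\frac14\tau^2(-d\tau^2+dx^2+dy^2+dz^2)$ for $t\le1$. If $\epsilon$ decays fast enough as
$t\to0$, then the two solutions of Theorem~\ref{T:non} therefore start with the same
isotropic big bang, and both can be joined to the mirror image of their common past.
\end{rem}

\end{document}
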